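\documentclass[11pt,reqno]{amsart}
\usepackage[a4paper,centering,vscale=0.8,hscale=0.78]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defin}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sy}{\mathbb{S}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\ip}[2]{\left\langle#1,#2\right\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Non-Newtonian fluids with modular growth]
{Global weak solutions for non-Newtonian fluids\\ with modular growth via a truncated chain rule}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the equations of unsteady incompressible non-Newtonian flow in dimension $d\geq2$ have a global weak solution satisfying the energy inequality, whenever stress and shear rate are linked by a maximal monotone graph governed by an isotropic Musielak--Orlicz function growing faster than the power $2d/(d+2)$. We need no doubling condition, no polynomial upper bound, no continuity in time or space, and no regularity of the bounded domain. In the plane every superlinear growth is admissible, which settles the existence problem for unsteady planar Prandtl--Eyring fluids. Measurable and concentration-dependent exponents are covered in the whole range above $2d/(d+2)$. The proof shares the modular viewpoint of Menovschikov, Molchanova and Scarpa, but treats equations that cannot be tested with their own solution. Its main tool is a truncated chain rule, proved without Korn's inequality, singular integrals or pressure estimates.
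\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

The subject of this paper is the system
\begin{equation}\label{eq0}
\begin{cases}
\partial_tu+\dv(u\otimes u)-\dv S+\nabla\pi=f,\qquad \dv u=0 &\text{in } Q:=(0,T)\times\Omega,\\
(Du,S)\in\A(t,x) &\text{in } Q,\\
u=0\quad\text{on }(0,T)\times\partial\Omega,\qquad u(0)=u_0,
\end{cases}
\end{equation}
which describes an incompressible fluid in a bounded open set $\Omega\subset\R^d$, $d\geq2$, up to an arbitrary time $T>0$. Here $u$ is the velocity, $Du$ its symmetric gradient, $\pi$ the pressure and $S$ the viscous stress. The rheology is encoded in the maximal monotone graphs $\A(t,x)$.

Existence of weak solutions for large data is best understood for the power law $S=|Du|^{p-2}Du$. Ladyzhenskaya \cite{Lad} and Lions \cite{Lions} treated $p\geq(3d+2)/(d+2)$, where $u$ is an admissible test function and monotonicity methods apply. The bound was lowered to $p>3d/(d+2)$ for periodic flows (see \cite{MNRR}), and to $p>2(d+1)/(d+2)$ on general domains by Wolf \cite{Wolf}. Diening, R\r{u}\v{z}i\v{c}ka \& Wolf \cite{DRW} then reached
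\[
p>p_0:=\frac{2d}{d+2},
\]
the range in which the energy controls the convective term compactly. Their proof rests on the Lipschitz truncation of Acerbi \& Fusco \cite{AcF}, in the parabolic form of Kinnunen \& Lewis \cite{KL}. A solenoidal version is due to Breit, Diening \& Schwarzacher \cite{BDS}.

Much less is known when the law does not behave like a single power. Bul\'i\v{c}ek, Gwiazda, M\'alek \& \'Swierczewska-Gwiazda \cite{BGMS} deal with graphs of Orlicz growth, with Navier's slip, assuming the conditions $\Delta_2$ and $\nabla_2$ and a lower bound by a power $p>p_0$. Rapid growth is allowed in \cite{GS,CGSW}, but with the lower exponent $(3d+2)/(d+2)$. For general convex potentials, Abbatiello \& Feireisl \cite{AF} construct dissipative solutions, for which the constitutive relation is not obtained pointwise. Three well-known models show what is missing.

The first is the Prandtl--Eyring fluid \cite{Eyr},
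\begin{equation}\label{eyring}
S=\operatorname{arsinh}(|Du|)\,\frac{Du}{|Du|},
\end{equation}
whose energy space is $L\log L$. Steady planar flows were constructed by Breit, Diening \& Fuchs \cite{BDF}. To our knowledge, the unsteady planar problem \eqref{eq0} has remained open. The difficulty is that Korn's inequality holds in an Orlicz space only under both $\Delta_2$ and $\nabla_2$ \cite{BD}, and the same is true of the singular integrals that give the pressure. Both tools enter the parabolic truncations quoted above.

The second is the electrorheological fluid \cite{Ruz}, where $p=p(t,x)$. Log-H\"older continuous exponents are studied in \cite{Kal}. Discontinuities in time are allowed in \cite{BGSW} for $p\geq(3d+2)/(d+2)$. Zhikov's compensated compactness method \cite{Zhi} handles measurable exponents, with a lower bound larger than $p_0$ and a restriction on $\sup p$. We know of no result for general bounded measurable exponents with $\inf p>p_0$. The third is the synovial fluid, where $p$ depends on a transported concentration. The theory in \cite{BP,Ko} takes $p$ large enough to make the concentration H\"older continuous.

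We solve all three problems by one argument. It shares the modular viewpoint of Menovschikov, Molchanova \& Scarpa \cite{MMS}, who study abstract gradient flows. They drop the reflexive energy space and measure the solution and the nonlinearity only through a convex modular and its conjugate. Compactness then comes from uniform integrability. The nonlinearity is identified through a chain rule, proved by convolution, in which Young's inequality supplies the domination.

Their chain rule does not apply to \eqref{eq0}, because $u\otimes u$ lies outside the conjugate modular space. Our first main result, Theorem~\ref{thm:chain}, is a substitute. Suppose that $w$ is solenoidal and $\partial_tw-\dv G$ is a gradient, with $Dw$ and $G$ merely integrable. Then, for a cut-off function $\eta$ and all $\lambda,K>0$,
\begin{equation}\label{informal}
\Big|\int\eta\,\mathsf T_\lambda(Dw):\mathsf T_K(G)\Big|
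\leq C\int\Big[K(|Dw|-\lambda)_++\lambda(|G|-K)_+\Big]+\text{lower order terms},
\end{equation}
where $\mathsf T_\lambda$ is the truncation at height $\lambda$ and $C$ depends only on $d$. No modular appears in \eqref{informal}. Along a sequence of approximate solutions, it turns into a pointwise inequality for the Young measure. The modular is used only at this stage, to balance $\lambda$ against $K$ separately at each point. This is why neither doubling nor continuity is needed.

Our second main result, Theorems~\ref{thm:ex}--\ref{thm:stab}, is existence and weak stability for \eqref{eq0} for all isotropic modulars that grow faster than $s^{p_0}$. We make no claim on uniqueness, on anisotropic modulars, or on power laws with $p\leq p_0$. See \cite{BMS} for non-uniqueness when $p<p_0$.

Some ingredients are borrowed. Modifying the test function where a maximal function is large is the principle of \cite{AcF,KL,DRW,BDS}. Localizing Calder\'on's reproducing formula by level sets of a maximal function goes back to \cite{Cal}. Div--curl relations for Young measures are used in \cite{DHM}, and Lipschitz truncation yields a div--curl lemma with $W^{-1,1}$ compactness in \cite{CDM}. The new point is the test function \eqref{zeta} and the resulting inequality \eqref{informal}. This test function is solenoidal by construction, is given by a symmetric operator acting on $w$, and is estimated through $Dw$ instead of $\nabla w$.

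Section~\ref{sec:prel} contains preliminaries, and Section~\ref{sec:setting} the assumptions and the statements. The truncated chain rule is proved in Section~\ref{sec:chain}, existence and stability in Section~\ref{sec:proof}. Section~\ref{sec:appl} returns to the models above.

\section{Preliminaries on modulars and Young measures}
\label{sec:prel}

We write $z=(t,x)$, and $\Sy$ for the space of symmetric traceless $d\times d$ matrices, with scalar product $\xi:\sigma$. The integral of $g$ with respect to a measure $\mu$ is denoted by $\ip\mu g$.

By a \emph{Young function} we mean a convex $\Psi\colon[0,\infty)\to[0,\infty)$ with $\Psi(0)=0$ and $\Psi(s)/s\to\infty$ as $s\to\infty$. Its conjugate $\Psi^*(\tau):=\sup_{s\geq0}(s\tau-\Psi(s))$ is again a Young function.

For $\lambda>0$, let $\mathsf T_\lambda$ be the projection onto the closed ball of radius $\lambda$, so that $|\xi-\mathsf T_\lambda\xi|=(|\xi|-\lambda)_+$. For $\lambda,K>0$ and arbitrary matrices $\xi,\sigma$, set
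\[
P_{\lambda,K}(\xi,\sigma):=\mathsf T_\lambda\xi:\mathsf T_K\sigma,\qquad
\Theta_{\lambda,K}(\xi,\sigma):=K(|\xi|-\lambda)_++\lambda(|\sigma|-K)_+.
\]
Both functions are globally Lipschitz in $(\xi,\sigma)$. The first lemma shows how a modular bound removes the truncation.

\begin{lem}\label{lem:modular}
Let $\mu$ be a probability measure on $\Sy\times\Sy$ such that $\Psi(\gamma|\xi|)+\Psi^*(\gamma|\sigma|)$ is $\mu$-integrable, for some Young function $\Psi$ and some $\gamma>0$. Suppose that, for a constant $C$,
\begin{equation}\label{pointwise}
|\ip\mu{P_{\lambda,K}}|\leq C\ip\mu{\Theta_{\lambda,K}}\qquad\forall\,\lambda,K>0.
\end{equation}
Then $\xi:\sigma$ is $\mu$-integrable and $\ip\mu{\xi:\sigma}=0$.
\end{lem}

\begin{proof}
Given $\Lambda>0$, choose $\lambda,K$ with $\Psi(\gamma\lambda)=\Psi^*(\gamma K)=\Lambda$. Both tend to infinity with $\Lambda$, and Young's inequality gives $\gamma^2\lambda K\leq2\Lambda$. By convexity, $|\xi|/\lambda\leq\Psi(\gamma|\xi|)/\Lambda$ if $|\xi|>\lambda$, and $|\sigma|/K\leq\Psi^*(\gamma|\sigma|)/\Lambda$ if $|\sigma|>K$. Hence
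\begin{align*}
\gamma^2\Theta_{\lambda,K}(\xi,\sigma)&\leq2\Psi(\gamma|\xi|)\one_{\{|\xi|>\lambda\}}+2\Psi^*(\gamma|\sigma|)\one_{\{|\sigma|>K\}},\\
\gamma^2|P_{\lambda,K}(\xi,\sigma)|&\leq\gamma^2|\xi||\sigma|\leq\Psi(\gamma|\xi|)+\Psi^*(\gamma|\sigma|).
\end{align*}
Let $\Lambda\to\infty$ in \eqref{pointwise} and use dominated convergence on both sides.
\end{proof}

We use the following standard facts on Young measures; see \cite{Ball} and \cite[\S3]{Mul}.

\begin{lem}\label{lem:young}
Every bounded sequence in $L^1(Q;\R^N)$ has a subsequence $(Z_n)_n$ that generates a measurable family $(\nu_z)_{z\in Q}$ of probability measures on $\R^N$. For every Carath\'eodory function $g$ on $Q\times\R^N$ the following hold:
\begin{enumerate}
\item if $g\geq0$, then $\int_Q\ip{\nu_z}{g(z,\cdot)}dz\leq\liminf_n\int_Qg(z,Z_n)\,dz$;
\item if $(g(\cdot,Z_n))_n$ is uniformly integrable, it converges weakly in $L^1(Q)$ to $\ip{\nu_z}{g(z,\cdot)}$.
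\end{enumerate}
Both properties persist, with the same $\nu$, for any sequence $Z_n'$ with $Z_n'-Z_n\to0$ in measure. If almost every $\nu_z$ is a Dirac mass, then $Z_n$ converges in measure.
\end{lem}

Finally, we recall the Sobolev--Korn inequality. It is needed only for the compactness of the velocities. For $d\geq3$ it follows from the inequalities of Korn and Sobolev. For $d=2$, where $p_0=1$, see \cite{Str} and \cite[Ch.~II]{Tem}. The constant does not depend on the size of the cube, since the Sobolev conjugate of $p_0$ is $2$.

\begin{lem}\label{lem:korn}
Let $\Gamma\subset\R^d$ be a cube, and let $\Pi_\Gamma$ be the orthogonal projection of $L^2(\Gamma)^d$ onto the affine fields with skew-symmetric gradient. Then
\[
\norm{v-\Pi_\Gamma v}_{L^2(\Gamma)}\leq C(d)\norm{Dv}_{L^{p_0}(\Gamma)}\qquad\forall\,v\in C^\infty(\overline\Gamma)^d.
\]
\end{lem}

\section{Setting and main results}
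\label{sec:setting}

\subsection{Assumptions}
The set $\Omega\subset\R^d$ is open and bounded. On the constitutive law we assume the following.

\begin{description}
\item[H0] $\Phi\colon Q\times[0,\infty)\to[0,\infty)$ is convex in the second variable, $\Phi(\cdot,0)=0$, and $\Phi(\cdot,s)\in L^1(Q)$ for every $s\geq0$.
\item[H1] For every $M>0$ there is $k_M\in L^1(Q)$ such that, for almost every $z$,
\[
\Phi(z,s)\geq Ms^{p_0}-k_M(z)\qquad\forall\,s\geq0.
\]
\end{description}
Since $p_0\geq1$, almost every $\Phi(z,\cdot)$ is a Young function. Its conjugate is denoted by $\Phi^*(z,\cdot)$.

\begin{description}
\item[H2] For almost every $z$, the set $\A(z)\subset\Sy\times\Sy$ is a maximal monotone graph containing $(0,0)$. The resolvents $J_\tau(z,\xi):=(I+\tau\A(z))^{-1}\xi$, $\tau>0$, are measurable in $z$. There are $\gamma>0$ and $m\in L^1(Q)$ such that
\begin{equation}\label{coerc}
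\xi:\sigma\geq\Phi(z,\gamma|\xi|)+\Phi^*(z,\gamma|\sigma|)-m(z)\qquad\forall\,(\xi,\sigma)\in\A(z).
\end{equation}
\end{description}

\begin{remark}[Assumption {\bf H1}]
If $\Phi$ does not depend on $z$, then {\bf H1} means that $\Phi(s)/s^{p_0}\to\infty$. For $d=2$ this holds for every Young function. The condition is necessary for energy bounds to give compactness in $L^2$. Indeed, suppose that $\Phi(s_j)\leq Cs_j^{p_0}$ with $s_j\to\infty$. Take $x_0\in\Omega$, a nonzero solenoidal $v\in C^\infty_c(\R^d)^d$ with $|Dv|\leq1$, and $r_j:=s_j^{-2/(d+2)}$. The fields $v_j:=r_j^{-d/2}v((\cdot-x_0)/r_j)$ concentrate at $x_0$ with constant $L^2$ norm, while $\int\Phi(|Dv_j|)$ stays bounded.
\end{remark}

\begin{remark}[Assumption {\bf H2}]\label{rem:H2}
If $\A(z)$ is the subdifferential of $\xi\mapsto\Phi(z,|\xi|)$, then {\bf H2} holds with $\gamma=1$ and $m=0$, by the equality case of Young's inequality. In general, $\A(z)$ need not have a potential, and it may be multivalued in both directions.
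\end{remark}

\subsection{The variational setting}
Let $\mathcal V$ be the space of solenoidal fields in $C^\infty_c(\Omega)^d$. Let $H$ be its closure in $L^2(\Omega)^d$, whose scalar product is denoted by $(\cdot,\cdot)$. Let $V$ be its closure in the norm $\norm v_{L^2}+\norm{Dv}_{L^{p_0}}$. Membership in $V$ expresses the no-slip condition. The data satisfy
\begin{equation}\label{data}
u_0\in H,\qquad f\in L^1(0,T;L^2(\Omega)^d).
\end{equation}
The symbol $C_w$ stands for weakly continuous functions.

\begin{defin}\label{def:sol}
A weak solution of \eqref{eq0} is a pair $(u,S)$ with
\begin{gather*}
u\in C_w([0,T];H)\cap L^{p_0}(0,T;V),\qquad S\in L^1(Q;\Sy),\\
\Phi(\cdot,\gamma|Du|),\ \Phi^*(\cdot,\gamma|S|)\in L^1(Q),\qquad (Du(z),S(z))\in\A(z)\quad\text{for a.e. }z\in Q,
\end{gather*}
such that, for all $\phi\in\mathcal V$ and $t\in[0,T]$,
\begin{equation}\label{weak}
(u(t),\phi)+\int_0^t\!\!\int_\Omega(S-u\otimes u):D\phi=(u_0,\phi)+\int_0^t(f,\phi),
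\end{equation}
and such that, for $s=0$ and for almost every $s\in(0,T)$,
\begin{equation}\label{energy}
\frac12\norm{u(t)}_H^2+\int_s^t\!\!\int_\Omega Du:S\leq\frac12\norm{u(s)}_H^2+\int_s^t(f,u)\qquad\forall\,t\in[s,T].
\end{equation}
\end{defin}

\subsection{Main results}
The first result is local and does not involve {\bf H0--H2}.

\begin{thm}[Truncated chain rule]\label{thm:chain}
Let $U=I\times B$, where $I$ is a bounded open interval and $B\subset\R^d$ is an open ball. Let $w\in C_w(\overline I;L^2(B)^d)$ be solenoidal with $Dw\in L^1(U;\Sy)$, and let $G\in L^1(U;\R^{d\times d})$ be symmetric. Assume that
\begin{equation}\label{eqw}
\frac d{dt}\int_Bw\cdot\phi=-\int_BG:D\phi\quad\text{in }\mathcal D'(I),\qquad\text{for all solenoidal }\phi\in C_c^\infty(B)^d.
\end{equation}
Let $\eta\in C_c^\infty(U;[0,1])$ and $\lambda,K,R>0$ satisfy
\begin{equation}\label{smallR}
\supp\eta+\big([-\lambda R^2/K,\lambda R^2/K]\times\overline B_{4R}(0)\big)\subset U.
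\end{equation}
Then, with a constant $C$ depending only on $d$,
\begin{equation}\label{chain}
\Big|\int_U\eta\,P_{\lambda,K}(Dw,G)\Big|\leq C\int_U\Theta_{\lambda,K}(Dw,G)+C\int_U\omega|G|+C\lambda^2R^2\norm{\partial_t\eta}_{L^1(U)}.
\end{equation}
Here $\omega(t):=R^{-1-d/2}w^\sharp(t)+\lambda R\norm{\nabla\eta}_\infty$, and $w^\sharp$ is the Hardy--Littlewood maximal function of $t\mapsto\one_I(t)\norm{w(t)}_{L^2(B)}$.
\end{thm}

The second result answers the existence question.

\begin{thm}[Existence of solutions]\label{thm:ex}
Assume {\bf H0--H2} and \eqref{data}. Then \eqref{eq0} has a weak solution.
\end{thm}

It follows from a stability theorem, which we state in a form that also applies to coupled systems. Note that $(\xi,\sigma)\in\A(z)$ if and only if $\xi=J_1(z,\xi+\sigma)$.

\begin{thm}[Weak stability]\label{thm:stab}
Assume {\bf H0--H2} and \eqref{data}. Let $u_n\in C_w([0,T];H)\cap L^{p_0}(0,T;V)$ and $E_n,S_n,N_n\in L^1(Q;\Sy)$ satisfy the following:
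\begin{itemize}
\item[(a)] the pair $(u_n,S_n+N_n)$ satisfies \eqref{weak};
\item[(b)] $E_n:S_n\geq0$, and $u_n$ satisfies \eqref{energy} with $E_n:S_n$ in place of $Du:S$;
\item[(c)] $(|Du_n|^{p_0})_n$ and $(S_n)_n$ are uniformly integrable, and $N_n\to0$ in $L^1(Q)$;
\item[(d)] $Du_n-E_n\to0$ and $E_n-J_1(\cdot,E_n+S_n)\to0$ in measure.
\end{itemize}
Then, along a subsequence, $u_n\to u$ in $L^2(Q)$ and $(Du_n,S_n)\rightharpoonup(Du,S)$ in $L^1(Q)$, where $(u,S)$ is a weak solution of \eqref{eq0}. If almost every $\A(z)$ is strictly monotone, then also $Du_n\to Du$ in measure.
\end{thm}

\section{Proof of the truncated ``chain rule''}
\label{sec:chain}

In this section we prove Theorem~\ref{thm:chain}. All constants $C$ depend only on $d$. We set
\[
\alpha:=\frac\lambda K,\qquad h:=(|Dw|+\alpha|G|)\one_U,\qquad
\bar h_r(t,x):=r^{-d}\int_{B_{2r}(x)}h(t,y)\,dy.
\]
We denote by $U_R$ the set of points $(t,x)$ with $[t-\alpha R^2,t+\alpha R^2]\times\overline B_{2R}(x)\subset U$.

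\subsection{Space-regularization}
For a function $g$ on $\R^d$, write $g_r:=r^{-d}g(\cdot/r)$, and normalize the Fourier transform by $\hat g(0)=\int g$. Convolutions act on $x$ only.

We first recall Calder\'on's formula with compact supports (cf.~\cite{FJW}). Fix a nonzero real radial $\rho\in C_c^\infty(B_1(0))$ and put $\psi:=\Delta\rho$. Multiplying $\rho$ by a constant, we can assume that $\int_0^\infty\hat\psi(rk)^2\,dr/r=1$ for $k\neq0$. Define $\theta$ by
\[
\hat\theta(k):=1-\int_0^1\hat\psi(rk)^2\,\frac{dr}r.
\]
This function is smooth and equals $\int_1^\infty\hat\psi(rk)^2\,dr/r$ for $k\ne0$. Thus $\theta$ is a Schwartz function, $\int\theta=1$, and
\begin{equation}\label{calderon}
\int_a^b\psi_r*\psi_r\,\frac{dr}r=\theta_a-\theta_b,\qquad0<a\leq b.
\end{equation}
Taking $b=1$ and letting $a\to0$, we see that $\supp\theta\subset\overline B_2(0)$.

For a vector field $v$, set
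\[
L_rv:=r^2(\Delta-\nabla\dv)(\rho_r*v).
\]
Then $L_rv=\kappa_r*v$, where $\kappa$ is a smooth, even, symmetric matrix field supported in $B_1(0)$, with solenoidal rows. In particular, $L_r$ is a symmetric operator and $L_rv$ is always solenoidal. If $v$ is itself solenoidal, then $\Delta v=2\dv Dv$, so that
\begin{equation}\label{Lsol}
L_rv=\psi_r*v=2r^2\dv(\rho_r*Dv).
\end{equation}

Let $\overline B_{2R}(x)\subset B$ and $0<a,r\leq R$. By \eqref{calderon} and \eqref{Lsol}, at $(t,x)$ we have
\begin{equation}\label{Y}
Y_a:=\int_a^RDL_r^2w\,\frac{dr}r=D(\theta_a*w)-D(\theta_R*w).
\end{equation}
The rows of the translates of $\kappa_r$ are admissible in \eqref{eqw}. Hence, at points whose distance from $\R^d\setminus B$ exceeds $r$,
\begin{equation}\label{eqL}
\partial_tL_rw=L_r\dv G.
\end{equation}
No pressure appears here. Since $w$ is weakly continuous, $L_rw(\cdot,x)$ and $Y_a(\cdot,x)$ are absolutely continuous on $I$. From \eqref{Lsol}--\eqref{eqL} and the scaling of the kernels we obtain, for almost every $t$,
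\begin{align}
|L_rw|&\leq Cr\,\bar h_r, & |\partial_tL_rw|&\leq\frac C{\alpha r}\,\bar h_r,\label{basic1}\\
|Y_a|&\leq C\bar h_a+CR^{-1-d/2}\norm{w(t)}_{L^2(B)}, & |\partial_tY_a|&\leq\frac C\alpha\int_a^R\bar h_r\,\frac{dr}{r^3}.\label{basic2}
\end{align}

\subsection{The good set}
The last bound involves all scales $r\geq a$, and we shall integrate it over a time interval of length $2\alpha a^2$. We therefore need cylinders of all aspect ratios below $\alpha$.

For $\beta>0$, let $\mathcal M_\beta g(t,x)$ be the supremum over $r>0$ of the averages of $|g|$ on the cylinders $(t-\beta r^2,t+\beta r^2)\times B_r(x)$. This function is lower semicontinuous. The operator $\mathcal M_\beta$ is of weak type $(1,1)$, and a rescaling of time shows that the constant does not depend on $\beta$. Define the closed set
\[
F:=\big\{z\in\R^{1+d}:\ \mathcal M_{4^{-j}\alpha}h(z)\leq3\cdot2^j\lambda\quad\text{for all }j=0,1,2,\dots\big\}.
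\]
If $z\notin F$, then $\mathcal M_{4^{-j}\alpha}\big((h-2\lambda)_+\big)(z)>2^j\lambda$ for some $j$. Moreover, $K(h-2\lambda)_+\leq\Theta_{\lambda,K}(Dw,G)\one_U$. Summing the weak type estimates over $j$, we get
\begin{equation}\label{bad}
\lambda K\,|\R^{1+d}\setminus F|\leq C\int_U\Theta_{\lambda,K}(Dw,G).
\end{equation}
In particular, $F$ is not empty. Lebesgue's differentiation theorem gives $h\leq3\lambda$ almost everywhere in $F$, whence
\begin{equation}\label{onF}
|Dw|\leq3\lambda,\qquad|G|\leq3K\qquad\text{a.e.~in }F\cap U.
\end{equation}

For $0<\eps<R/2$, define $\delta=\delta_\eps>0$ by
\[
\delta(t,x)^2:=\eps^2+\min_{(t_0,x_0)\in F}\Big(\frac{|t-t_0|}\alpha+\frac{|x-x_0|^2}4\Big).
\]
Then $\delta$ is $\frac12$-Lipschitz in $x$, and $\delta^2$ is $\frac1\alpha$-Lipschitz in $t$. Also $\delta\geq\eps$, with equality on $F$.

\begin{lem}\label{lem:bounds}
If $z=(t,x)\in U_R$ and $\delta(z)/2\leq a\leq R$, then
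\[
|L_aw(z)|\leq C\lambda a,\qquad|Y_a(z)|\leq C\lambda+C\omega(t).
\]
\end{lem}

\begin{proof}
There is $z_0=(t_0,x_0)\in F$ with $|t-t_0|\leq4\alpha a^2$ and $|x-x_0|\leq4a$. Put $I_a:=(t-\alpha a^2,t+\alpha a^2)\subset I$. Given $r\geq a$, choose $j\geq0$ with $r\leq2^ja<2r$. Then
\[
I_a\times B_{2r}(x)\subset(t_0-36\alpha a^2,t_0+36\alpha a^2)\times B_{6\cdot2^ja}(x_0).
\]
The cylinder on the right is one of those in the definition of $\mathcal M_{4^{-j}\alpha}h(z_0)$. Its volume is at most $C\alpha a^2r^d$, and the average of $h$ on it is at most $3\cdot2^j\lambda\leq6\lambda r/a$. Therefore
\begin{equation}\label{average}
\int_{I_a}\bar h_r(s,x)\,ds\leq C\lambda\alpha ar\qquad\forall\,r\geq a.
\end{equation}
Every absolutely continuous function $g$ satisfies $|g(t)|\leq|I_a|^{-1}\int_{I_a}|g|+\int_{I_a}|g'|$. For $g=L_aw(\cdot,x)$, the bounds \eqref{basic1} and \eqref{average} with $r=a$ give the first claim. For $g=Y_a(\cdot,x)$, the bounds \eqref{basic2} and \eqref{average} give
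\[
|Y_a(z)|\leq C\lambda+CR^{-1-d/2}w^\sharp(t)+C\lambda a\int_a^R\frac{dr}{r^2},
\]
which implies the second.
\end{proof}

\subsection{The test function}
Fix a smooth $\chi\colon[0,\infty)\to[0,1]$ with $\chi=1$ on $[0,1]$ and $\chi=0$ on $[4,\infty)$. Put $\chi^r(z):=\chi(\delta(z)^2/r^2)$ and define
\begin{equation}\label{zeta}
\zeta_\eps:=\int_0^RL_r\big(\eta\,\chi^r\,L_rw\big)\,\frac{dr}r.
\end{equation}
The integrand vanishes for $r\leq\eps/2$. Thus $\zeta_\eps$ is smooth in $x$, solenoidal, and supported in $\Sigma:=\supp\eta+(\{0\}\times\overline B_R(0))$. Since $\chi^r(z)\neq0$ forces $r>\delta(z)/2$, Lemma~\ref{lem:bounds} yields
\begin{equation}\label{chiL}
|L_rw|\leq C\lambda r\qquad\text{on }U_R\cap\{\chi^r\neq0\},\quad 0<r\leq R.
\end{equation}

\begin{lem}\label{lem:zeta}
We have $|D\zeta_\eps|\leq C(\lambda+\omega)$ in $U$, and
\[
\limsup_{\eps\to0}|D\zeta_\eps-\eta Dw|\leq C\omega\qquad\text{a.e.~in }F\cap U.
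\]
\end{lem}

\begin{proof}
Outside $\Sigma$, both $\zeta_\eps$ and $\eta$ vanish. Let $z=(t,x)\in\Sigma$. By \eqref{smallR}, we have $\{t\}\times B_R(x)\subset U_R$.

{\sc Step 1}. The kernel of $DL_r$ is supported in $B_r(0)$ and bounded by $Cr^{-1-d}$. By \eqref{chiL},
\begin{equation}\label{onescale}
\begin{gathered}
|DL_r(\chi^rL_rw)(z)|\leq C\lambda,\\
|DL_r(\eta\chi^rL_rw)(z)-\eta(z)DL_r(\chi^rL_rw)(z)|\leq C\lambda r\norm{\nabla\eta}_\infty.
\end{gathered}
\end{equation}
On $\{t\}\times B_r(x)$ we have $|\delta-\delta(z)|\leq r/2$. So, on this set, $\chi^r=1$ if $r\geq2\delta(z)$, and $\chi^r=0$ if $r\leq2\delta(z)/5$. Put $a:=\min\{2\delta(z),R\}$. Integrating the second estimate in \eqref{onescale}, we find
\begin{equation}\label{split}
\big|D\zeta_\eps(z)-\eta(z)\big(Y_a(z)+X_\eps(z)\big)\big|\leq C\lambda R\norm{\nabla\eta}_\infty,\qquad
X_\eps(z):=\int_{a/5}^aDL_r(\chi^rL_rw)(z)\,\frac{dr}r.
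\end{equation}
The first estimate in \eqref{onescale} gives $|X_\eps(z)|\leq C\lambda$. If $a=R$, then $Y_a=0$. Otherwise Lemma~\ref{lem:bounds} applies to $Y_a(z)$. This proves the first claim.

{\sc Step 2}. Suppose in addition that $z\in F$, that $x$ is a Lebesgue point of $Dw(t,\cdot)$, and that $\norm{w(t)}_{L^2(B)}\leq w^\sharp(t)$. The last two conditions hold almost everywhere. Now $a=2\eps$. Since \eqref{Lsol} is unchanged when a constant matrix is subtracted from $Dv$,
\[
|X_\eps(z)|\leq C\eps^{-d}\int_{B_{4\eps}(x)}|Dw(t,y)-Dw(t,x)|\,dy\to0.
\]
By \eqref{Y}, $Y_{2\eps}(z)\to Dw(z)-D(\theta_R*w)(z)$, and $|D(\theta_R*w)(z)|\leq C\omega(t)$. The second claim follows from \eqref{split}.
\end{proof}

\subsection{Conclusion}
Multiply \eqref{eqL} by $\eta\chi^rL_rw$, integrate over $U$, and then integrate with respect to $dr/r$ on $(0,R)$. The ordinary chain rule in $t$, together with the symmetry of $L_r$ and of $G$, gives
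\begin{equation}\label{identity}
\int_UG:D\zeta_\eps=\frac12\int_0^R\!\!\int_U\big(\chi^r\partial_t\eta+\eta\,\partial_t\chi^r\big)|L_rw|^2\,dz\,\frac{dr}r.
\end{equation}
By \eqref{chiL}, the term containing $\partial_t\eta$ is bounded by $C\lambda^2R^2\norm{\partial_t\eta}_{L^1(U)}$.

The function $\delta^2$ attains its minimum at every point of $F$, so $\partial_t\chi^r=0$ almost everywhere in $F$. Outside $F$ we have
\[
|\partial_t\chi^r|\leq\frac C{\alpha r^2}\,\one_{\{\delta/2\leq r\leq\delta\}}.
\]
By Lemma~\ref{lem:bounds}, the term containing $\partial_t\chi^r$ is thus bounded by $C\lambda^2\alpha^{-1}|U\setminus F|=C\lambda K|U\setminus F|$.

We let $\eps\to0$ in \eqref{identity}, using Lemma~\ref{lem:zeta}. The reverse Fatou lemma applies, because $G$ is integrable, $\omega$ is bounded, and \eqref{onF} holds. We obtain
\[
\Big|\int_{F\cap U}\eta\,Dw:G\Big|\leq C\lambda K|U\setminus F|+C\lambda\int_{U\setminus F}|G|+C\int_U\omega|G|+C\lambda^2R^2\norm{\partial_t\eta}_{L^1(U)}.
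\]
On $U\setminus F$ we use $\lambda|G|\leq\lambda K+\Theta_{\lambda,K}(Dw,G)$ and $|P_{\lambda,K}|\leq\lambda K$. On $F\cap U$, the bounds \eqref{onF} give
\[
|Dw:G-P_{\lambda,K}(Dw,G)|\leq|G|(|Dw|-\lambda)_++\lambda(|G|-K)_+\leq3\Theta_{\lambda,K}(Dw,G).
\]
Together with \eqref{bad}, these estimates prove \eqref{chain}, and hence Theorem~\ref{thm:chain}.

\section{Proof of existence and stability}
\label{sec:proof}

In the first two subsections we construct a sequence satisfying (a)--(d). This reduces Theorem~\ref{thm:ex} to Theorem~\ref{thm:stab}, which is proved in the last two.

\subsection{The approximation}
For $q\geq d+1$, let $V_q\subset V$ be the closure of $\mathcal V$ in $W^{1,q}_0(\Omega)^d$. The next lemma is the classical result of \cite{Lad} and \cite[Ch.~2, \S5]{Lions}. We recall the argument to show that the boundary plays no role.

\begin{lem}\label{lem:LL}
Assume \eqref{data}. Let $\mathcal T\colon Q\times\Sy\to\Sy$ be a Carath\'eodory function, monotone in $\xi$, with $|\mathcal T(z,\xi)|\leq C(1+|\xi|^{q-1})$ and $\mathcal T(z,\xi):\xi\geq|\xi|^q/C$. Then there is $v\in C([0,T];H)\cap L^q(0,T;V_q)$ such that $(v,\mathcal T(\cdot,Dv))$ satisfies \eqref{weak}, and satisfies \eqref{energy} with equality for all $s\leq t$.
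\end{lem}

\begin{proof}
Take Galerkin approximations $v_k$ based on a sequence in $\mathcal V$ whose span is dense in $V_q$. Korn's inequality holds in $W^{1,q}_0$ of any open set, so the $v_k$ are bounded in $L^\infty(0,T;H)\cap L^q(0,T;V_q)$. By the argument of Subsection~\ref{ssec:comp}, a subsequence converges to some $v$, weakly in $H$ at each time and strongly in $L^2(Q)$. We may also assume that $\mathcal T(\cdot,Dv_k)\rightharpoonup\overline{\mathcal T}$ in $L^{q'}(Q)$.

Since $V_q\subset L^\infty(\Omega)^d$, we have $v\otimes v\in L^{q'}(Q)$. Hence $(v,\overline{\mathcal T})$ satisfies \eqref{weak} for all $\phi\in V_q$, and $\partial_tv\in L^{q'}(0,T;V_q^*)+L^1(0,T;H)$. As $\int_\Omega v\otimes v:Dv=0$, the classical chain rule gives continuity in $H$ and the energy equality. Comparing it with the energy equality for $v_k$, we get $\limsup_k\int_Q\mathcal T(\cdot,Dv_k):Dv_k\leq\int_Q\overline{\mathcal T}:Dv$. Minty's argument then yields $\overline{\mathcal T}=\mathcal T(\cdot,Dv)$.
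\end{proof}

Let $A_n(z,\xi):=n(\xi-J_{1/n}(z,\xi))$ be the Yosida approximation of $\A(z)$. It is measurable in $z$, monotone and $n$-Lipschitz in $\xi$, and vanishes at $\xi=0$. Let $u_n$ be given by Lemma~\ref{lem:LL} with $q=d+1$ and $\mathcal T(z,\xi)=A_n(z,\xi)+\frac1n|\xi|^{q-2}\xi$. Set
\[
E_n:=J_{1/n}(\cdot,Du_n),\qquad S_n:=A_n(\cdot,Du_n),\qquad N_n:=\tfrac1n|Du_n|^{q-2}Du_n.
\]
Then (a) holds. Moreover, $Du_n=E_n+\frac1nS_n$ and $(E_n,S_n)\in\A$ almost everywhere, so that $E_n:S_n\geq0$.

\subsection{Uniform estimates}\label{ssec:est}
The energy equality reads
\[
\frac12\norm{u_n(t)}_H^2+\int_s^t\!\!\int_\Omega\Big(E_n:S_n+\frac1n|S_n|^2+\frac1n|Du_n|^q\Big)=\frac12\norm{u_n(s)}_H^2+\int_s^t(f,u_n).
\]
This gives (b). For $s=0$, it also bounds every term on the left uniformly in $n$ and $t$. Consequently,
\[
\norm{Du_n-E_n}_{L^2(Q)}^2\leq C/n,\qquad\norm{N_n}_{L^{q'}(Q)}^{q'}\leq Cn^{1-q'},
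\]
and, by \eqref{coerc},
\[
\int_Q\Phi(z,\gamma|E_n|)+\Phi^*(z,\gamma|S_n|)\,dz\leq C.
\]
For every measurable $O\subset Q$ and every $M>0$, assumption {\bf H1} and Young's inequality now give
\[
\gamma^{p_0}\int_O|E_n|^{p_0}\leq\frac CM+\frac1M\int_O|k_M|,\qquad
\gamma\int_O|S_n|\leq\frac CM+\frac1M\int_O\Phi(z,M)\,dz.
\]
In view of {\bf H0}, the sequences $(|E_n|^{p_0})_n$ and $(S_n)_n$ are uniformly integrable. Since $p_0<2$, so is $(|Du_n|^{p_0})_n$. Thus (c) and (d) hold.

\subsection{Compactness of the velocities}\label{ssec:comp}
From now on, $(u_n,E_n,S_n,N_n)$ is any sequence satisfying (a)--(d). Subsequences are not relabelled.

By (b), the sequence $(u_n)_n$ is bounded in $H$ uniformly in time, and $(E_n:S_n)_n$ is bounded in $L^1(Q)$. By (a) and (c), the functions $t\mapsto(u_n(t),\phi)$ are equicontinuous for each $\phi\in\mathcal V$. The Arzel\`a--Ascoli and Dunford--Pettis theorems provide $u\in C_w([0,T];H)$ and $S\in L^1(Q;\Sy)$ with
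\[
u_n(t)\rightharpoonup u(t)\ \text{ in }H\text{ for all }t,\qquad Du_n\rightharpoonup Du\ \text{ in }L^{p_0}(Q),\qquad S_n\rightharpoonup S\ \text{ in }L^1(Q).
\]

Extend the elements of $H$ by zero. For $0<\ell\leq1$, cover $\Omega$ by at most $C\ell^{-d}$ cubes $\Gamma$ of a grid of side $\ell$, and let $\Pi_\ell$ act as $\Pi_\Gamma$ on each of them. We apply Lemma~\ref{lem:korn} and write $|Dv|\leq M+(|Dv|-M)_+$. Since $p_0\leq2$ and $2d/p_0=d+2$, we get, for $v\in V$ and $M>0$,
\[
\norm{v-\Pi_\ell v}_{L^2}\leq C\Big(\sum_\Gamma\norm{Dv}_{L^{p_0}(\Gamma)}^2\Big)^{1/2}\leq CM\ell+C\norm{(|Dv|-M)_+}_{L^{p_0}(\Omega)}.
\]
By (c), it follows that $\sup_n\norm{u_n-\Pi_\ell u_n}_{L^{p_0}(0,T;L^2)}\to0$ as $\ell\to0$. Since $\Pi_\ell$ has finite rank, $\Pi_\ell u_n\to\Pi_\ell u$ in $L^{p_0}(0,T;L^2)$ for each $\ell$. So $(u_n)_n$ is a Cauchy sequence in $L^{p_0}(0,T;H)$, and the uniform bound in $H$ gives
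\begin{equation}\label{strong}
u_n\to u\quad\text{in }L^2(Q).
\end{equation}
Therefore $(u,S)$ satisfies \eqref{weak}. Mazur's lemma shows that $u\in L^{p_0}(0,T;V)$.

\subsection{Passage to the limit}
Let $(\nu_z)_z$ be the Young measure generated by $(Du_n,S_n)$. By (d) it is also generated by $(E_n,S_n)$, and by (c) its barycentre is $(Du(z),S(z))$. Let $\mu_z$ be the translate of $\nu_z$ with barycentre zero.

{\sc Step 1}. We show that almost every $\mu_z$ satisfies \eqref{pointwise}. Set
\[
w_n:=u_n-u,\qquad G_n:=S_n-S+N_n-u_n\otimes u_n+u\otimes u.
\]
This pair satisfies the hypotheses of Theorem~\ref{thm:chain} on every cylinder $U=I\times B\subset Q$. By \eqref{strong} and (c), we have $G_n-(S_n-S)\to0$ in $L^1(Q)$. In particular, $(G_n)_n$ is uniformly integrable.

Fix $U,\eta,\lambda,K$ and a small $R$. The functions $w_n^\sharp$ are uniformly bounded, and they tend to zero in $L^2(I)$ by \eqref{strong} and the maximal theorem. Hence $\int_Uw_n^\sharp|G_n|\to0$. In \eqref{chain} we let first $n\to\infty$, using Lemma~\ref{lem:young}~(2) and the Lipschitz continuity of $P_{\lambda,K}$ and $\Theta_{\lambda,K}$, and then $R\to0$. This gives
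\[
\Big|\int_U\eta(z)\ip{\mu_z}{P_{\lambda,K}}dz\Big|\leq C(d)\int_U\ip{\mu_z}{\Theta_{\lambda,K}}dz.
\]
No derivative of $\eta$ is left, so we may let $\eta$ increase to $\one_U$. Shrinking $U$ to a point, we obtain \eqref{pointwise} for almost every $\mu_z$ and all rational $\lambda,K$. Since $\mu_z$ has a finite first moment, both sides are continuous in $(\lambda,K)$, and the claim follows.

{\sc Step 2}. We identify $S$. Apply Lemma~\ref{lem:young}~(1) to $(E_n,S_n)$ and $g=|\xi-J_1(z,\xi+\sigma)|\wedge1$. By (d), almost every $\nu_z$ is concentrated on $\A(z)$, where $\xi:\sigma\geq0$. The choice $g=\one_O(z)(\xi:\sigma)_+$ then gives, for measurable $O\subset Q$,
\begin{equation}\label{lsc}
\int_O\ip{\nu_z}{\xi:\sigma}dz\leq\liminf_{n\to\infty}\int_OE_n:S_n<\infty.
\end{equation}
By \eqref{coerc}, for almost every $z$ the function $\Phi(z,\gamma|\xi|)+\Phi^*(z,\gamma|\sigma|)$ is $\nu_z$-integrable. By convexity, the same is true for $\mu_z$ with $\gamma/2$ in place of $\gamma$. Lemma~\ref{lem:modular} with $\Psi=\Phi(z,\cdot)$ yields $\ip{\mu_z}{\xi:\sigma}=0$, that is,
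\begin{equation}\label{divcurl}
\ip{\nu_z}{\xi:\sigma}=Du(z):S(z)\qquad\text{for a.e. }z\in Q.
\end{equation}
For such $z$ and every $(\xi_0,\sigma_0)\in\A(z)$, we deduce
\[
(Du(z)-\xi_0):(S(z)-\sigma_0)=\ip{\nu_z}{(\xi-\xi_0):(\sigma-\sigma_0)}\geq0.
\]
By maximality, $(Du(z),S(z))\in\A(z)$. Moreover, $Du:S\in L^1(Q)$ by \eqref{lsc} and \eqref{divcurl}. So \eqref{coerc} gives the modular bounds of Definition~\ref{def:sol}.

{\sc Step 3}. By \eqref{strong}, we may assume that $u_n(s)\to u(s)$ in $H$ for almost every $s$. This also holds for $s=0$. For these $s$ we pass to the limit in (b), using the weak convergence of $u_n(t)$ and \eqref{lsc}--\eqref{divcurl} with $O=(s,t)\times\Omega$. This proves \eqref{energy}, so $(u,S)$ is a weak solution.

Finally, \eqref{divcurl} implies
\[
\iint(\xi-\xi'):(\sigma-\sigma')\,d\nu_z(\xi,\sigma)\,d\nu_z(\xi',\sigma')=0.
\]
If $\A(z)$ is strictly monotone, the integrand is positive whenever $\xi\neq\xi'$. The first marginal of $\nu_z$ is then a Dirac mass, and $Du_n\to Du$ in measure. The proofs of Theorems~\ref{thm:stab} and~\ref{thm:ex} are complete.

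\section{Applications}
\label{sec:appl}

Throughout this section, the data satisfy \eqref{data}.

\subsection{Prandtl--Eyring and other generalized Newtonian fluids}
Let $g\colon(0,\infty)\to[0,\infty)$ be nondecreasing, and consider the law
\[
S=g(|Du|)\frac{Du}{|Du|}.
\]
Jumps of $g$, including a yield stress $g(0+)>0$, are filled in as usual. This law is the subdifferential of $\Phi(|\xi|)$, where $\Phi(s):=\int_0^sg$. By Remark~\ref{rem:H2}, Theorem~\ref{thm:ex} provides a weak solution as soon as
\[
\lim_{s\to\infty}s^{-\frac{d-2}{d+2}}\,g(s)=\infty.
\]
For $g(s)=s^{p-1}$, this is the range $p>p_0$ of \cite{DRW}. For $d=2$, the only requirement is that $g$ be unbounded. The Prandtl--Eyring law \eqref{eyring} is therefore included, and so is any slower unbounded growth. For $d=3$, one may take $g(s)=s^{1/5}\log\log(e+s)$, or $g(s)=e^s-1$, or a function that oscillates between these two at infinity.

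\subsection{Frame-indifferent potentials}
Let $W\colon\Sy\to[0,\infty)$ be convex, with $W(0)=0$ and $W(\xi)/|\xi|^{p_0}\to\infty$. Assume that $W(\mathsf R\xi\mathsf R^\top)=W(\xi)$ for all orthogonal matrices $\mathsf R$. We claim that Theorem~\ref{thm:ex} applies to $\A=\partial W$ with $\Phi(s):=\max_{|\xi|\leq1}W(s\xi)$. Thus isotropy of the modular is no restriction for such potentials.

Indeed, let $\xi,e\in\Sy$ be unit matrices, with eigenvalues $\xi_i$ and $e_i$ in increasing order. Since both are traceless,
\[
\max_{\mathsf R}\,(\mathsf R\xi\mathsf R^\top):e\geq\sum_i\xi_ie_i=\frac1{2d}\sum_{i,j}(\xi_i-\xi_j)(e_i-e_j)>0.
\]
By compactness, the left-hand side is at least some $\gamma=\gamma(d)\in(0,1]$. Hence the convex hull of the orbit of any $\xi\in\Sy$ contains the ball of radius $\gamma|\xi|$, and
\[
\Phi(\gamma|\xi|)\leq W(\xi)\leq\Phi(|\xi|).
\]
The upper bound gives {\bf H1} and $W^*(\sigma)\geq\Phi^*(|\sigma|)$. Since $\xi:\sigma=W(\xi)+W^*(\sigma)$ on $\partial W$, condition \eqref{coerc} follows.

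\subsection{Electrorheological fluids}\label{ssec:ER}
Let $p_0<p^-\leq p^+<\infty$, and let $p\colon Q\to[p^-,p^+]$ be measurable. Let $\mathcal S\colon Q\times\Sy\to\Sy$ be a Carath\'eodory function, monotone in $\xi$, such that for some $a_1,a_2>0$
\begin{equation}\label{pgrowth}
\mathcal S(\cdot,0)=0,\qquad\mathcal S(\cdot,\xi):\xi\geq a_1|\xi|^{p(\cdot)}-a_2,\qquad|\mathcal S(\cdot,\xi)|\leq a_2(1+|\xi|)^{p(\cdot)-1}.
\end{equation}
The function $\Phi(z,s):=s^{p(z)}/p(z)$ satisfies {\bf H0--H1}. The graph of $\mathcal S(z,\cdot)$ is maximal monotone, with measurable resolvents. Since $|\mathcal S|^{p'}\leq C(1+|\xi|^p)$, condition \eqref{coerc} holds for small $\gamma$ and constant $m$. So \eqref{eq0} with $S=\mathcal S(\cdot,Du)$ has a weak solution, with no continuity of $p$ and no relation between $p^+$ and $p^-$.

\subsection{Chemically reacting fluids}
As the exponent needs no regularity, it may also depend on an unknown. Following \cite{BP,Ko}, we couple \eqref{eq0} with a concentration $c$ through
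\begin{equation}\label{chem}
S=\mathcal S(c,Du),\qquad\partial_tc+\dv\big(cu-b(c,Du)\nabla c\big)=0,\qquad c|_{\partial\Omega}=0,\qquad c(0)=c_0.
\end{equation}

\begin{thm}\label{thm:chem}
Let $p\colon\R\to[p^-,p^+]\subset(p_0,\infty)$, $b\colon\R\times\Sy\to[b_1,b_2]\subset(0,\infty)$ and $\mathcal S\colon\R\times\Sy\to\Sy$ be continuous. Assume that $\mathcal S$ is strictly monotone in $\xi$ and satisfies \eqref{pgrowth}, and let $c_0\in L^\infty(\Omega)$. Then there exist
\[
c\in L^\infty(Q)\cap L^2(0,T;H^1_0(\Omega))\cap H^1(0,T;H^{-1}(\Omega))
\]
and a weak solution $(u,S)$ of \eqref{eq0} for the graphs of $\mathcal S(c(z),\cdot)$, such that \eqref{chem} holds, the equation for $c$ being understood in $L^2(0,T;H^{-1}(\Omega))$.
\end{thm}

\begin{proof}
Let $q:=\max\{d+1,p^+\}$. Put $c_n(t):=c_0$ for $t\leq0$, and $\tilde c_n(t):=c_n(t-T/n)$. We proceed on consecutive intervals of length $T/n$, on each of which $\tilde c_n$ is already known. First we obtain $u_n$ from Lemma~\ref{lem:LL} with $\mathcal T(z,\xi)=\mathcal S(\tilde c_n(z),\xi)+\frac1n|\xi|^{q-2}\xi$. Then we solve the linear Dirichlet problem
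\[
\partial_tc_n+\dv\big(c_nu_n-b(\tilde c_n,Du_n)\nabla c_n\big)=0.
\]
Its drift is solenoidal and belongs to $L^2(0,T;L^\infty(\Omega)^d)$. The maximum principle and the energy estimate therefore give $|c_n|\leq\norm{c_0}_\infty$ and $2b_1\norm{\nabla c_n}_{L^2(Q)}^2\leq\norm{c_0}_{L^2}^2$.

Set $E_n:=Du_n$, $S_n:=\mathcal S(\tilde c_n,Du_n)$ and $N_n:=\frac1n|Du_n|^{q-2}Du_n$. As in Subsection~\ref{ssec:est}, the energy equality bounds $u_n$ in $L^\infty(0,T;H)$ and gives $N_n\to0$ in $L^1(Q)$. By \eqref{pgrowth}, it also bounds $Du_n$ in $L^{p^-}(Q)$ and $S_n$ in $L^{(p^+)'}(Q)$. Thus (a)--(c) hold.

The derivatives $\partial_tc_n$ are bounded in $L^2(0,T;H^{-1}(\Omega))$. By the Aubin--Lions lemma, $c_n\to c$ in $L^2(Q)$ along a subsequence, and hence also $\tilde c_n\to c$. Let $\A(z)$ be the graph of $\mathcal S(c(z),\cdot)$. It satisfies {\bf H0--H2} by Subsection~\ref{ssec:ER}. Since $J_1$ is $1$-Lipschitz,
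\[
|E_n-J_1(\cdot,E_n+S_n)|\leq|\mathcal S(\tilde c_n,Du_n)-\mathcal S(c,Du_n)|.
\]
The right-hand side tends to zero in measure, because $\mathcal S$ is locally uniformly continuous and $(Du_n)_n$ is bounded in $L^1(Q)$. So (d) holds as well.

Theorem~\ref{thm:stab} now provides a weak solution $(u,S)$, with $u_n\to u$ in $L^2(Q)$ and $Du_n\to Du$ in measure. In particular, $b(\tilde c_n,Du_n)\to b(c,Du)$ boundedly and in measure. Since $\nabla c_n\rightharpoonup\nabla c$ in $L^2(Q)$, we can pass to the limit in the equation for $c_n$.
\end{proof}

\end{document}
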